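\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}^k}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Hardness of Finding Matchings in Random Hypergraphs for\\ Low-Degree Polynomials, Boolean Circuits, and Local Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random $k$-uniform hypergraph on $n$ vertices, $k\ge3$, has a perfect matching once it has order $n\log n$ edges. The known proofs are not constructive, and it has remained open how many edges are needed to \emph{find} one. We show that stable algorithms need $n^{k/2-o(1)}$ edges. This class contains (a) low-degree polynomials, (b) bounded-depth Boolean circuits, and (c) local algorithms. We also give a polynomial-time algorithm that succeeds with $n^{k/2+\gamma}$ edges, for every $\gamma>0$.

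For hypergraphs of large constant average degree $d$, we determine the exact exponent of the best matching that a stable algorithm can find. It leaves a fraction $d^{-1/(k-2)+o(1)}$ of the vertices uncovered, and a local algorithm attains this. The greedy algorithm leaves a fraction of order $d^{-1/(k-1)}$, and the optimum leaves a fraction exponentially small in $d$.

The lower bounds set stability against an overlap gap property, following Gamarnik, Jagannath and Wein. The sharp exponent comes from a new many-solution overlap gap for matchings, which we prove by showing that the Bethe entropy of a nearly integral fractional matching is negative. A covering argument turns this statement about a single hypergraph into a bound on algorithms.
\end{abstract}

\section{Introduction}

This paper is about the search version of Shamir's problem. Let $\HH(n,p)$ be the random hypergraph on $[n]$ in which every $k$-set is an edge independently with probability $p$. We fix $k\ge3$ and write
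\[
p=d/n^{k-1},
\]
so that the average degree is about $d/(k-1)!$. We ask (a) for which $p$ a perfect matching can be found efficiently, and (b) how large a matching can be found when $d$ is a large constant.

For the first question, we prove that stable algorithms fail when $p\le n^{-k/2-\gamma}$, and that a polynomial-time algorithm succeeds when $p\ge n^{-k/2+\gamma}$. Perfect matchings already exist at $p=n^{-k+1+o(1)}$, so the hard range is polynomially wide. Near the existence threshold we rule out polynomials of degree $n^{1-o(1)}$, and polynomial-size circuits of depth $(1-\gamma)\log n/\log\log n$.

For the second question, we prove that the least uncovered fraction that stable algorithms can reach is $d^{-1/(k-2)+o_d(1)}$. The lower bound holds for all polynomials of degree $o(n)$. In both problems the success probability of the algorithm is shown to tend to zero.

\subsection*{The problems and the algorithms: earlier work and our results}

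\subsubsection*{Perfect matchings}
Schmidt and Shamir~\cite{SS83} gave the first bound on the existence threshold, and it was improved by Frieze and Janson~\cite{FJ95} and by Kim~\cite{Kim03}. Johansson, Kahn and Vu~\cite{JKV08} proved that the threshold is at $d=\Theta(\log n)$, and Kahn~\cite{Kah23} found the constant. The order of magnitude also follows from the fractional expectation-threshold theorem~\cite{FKNP21}. None of these proofs gives an efficient algorithm, in contrast with the case of graphs. Frieze and Sorkin~\cite{FS15} studied the corresponding algorithmic question for random three-dimensional assignment problems.

The usual constructive tool is absorption~\cite{RRS06,Mon19}. Ferber and Kwan~\cite{FK22} used absorbers of bounded size to prove Dirac-type theorems in $\HH(n,p)$ for $p\ge\max(n^{-k/2+\gamma},Cn^{-k+2})$. Such absorbers do not exist below $n^{-k/2}$. Our algorithm is a short implementation of the same method, valid down to $n^{-k/2+\gamma}$ for every $k\ge3$. Our lower bound shows that this density is a barrier for every stable algorithm, whether or not it uses absorbers. We know of no earlier lower bound for this search problem in any of our three models.

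\subsubsection*{Near-perfect matchings}
When $d$ is a large constant, iterating the fragmentation lemma of~\cite{FKNP21} gives a matching that misses only an $\ee^{-\Omega(d)}$ fraction of the vertices. Random regular hypergraphs of large constant degree even have perfect matchings~\cite{CFMR96}. We do not use these facts, but they show that our lower bound is not vacuous.

The nibble and the random greedy algorithm stop at an uncovered fraction of about $d^{-1/(k-1)}$; see~\cite{AKS97,BB19}. For regular simple hypergraphs with $k>3$, Kang, K\"uhn, Methuku and Osthus~\cite{KKMO23} used augmenting stars to improve this exponent by $\Theta(k^{-3})$. In the random model we reach the exponent $1/(k-2)$, an improvement of order $k^{-2}$, and we prove that no stable algorithm does better. Our algorithm uses alternating structures as in~\cite{FS15,KKMO23}, and it applies them locally in the spirit of~\cite{NO08}.

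\subsubsection*{Stable algorithms}
We use a single notion of stability, a bound on total influence. Gamarnik, Jagannath and Wein~\cite{GJW24} observed that both low-degree polynomials and shallow circuits have this property. Like all results of this type, ours do not exclude every polynomial-time algorithm. Random linear equations and the examples of~\cite{LS24} show that an overlap gap can coexist with an efficient unstable algorithm. We know of no such algorithm here.

\subsection*{Overlap Gaps as an Obstruction}
The overlap gap property (OGP) says that solutions cannot lie at certain intermediate distances from one another. Gamarnik and Sudan~\cite{GS17} used it against local algorithms, and Rahman and Vir\'ag~\cite{RV17} sharpened it by considering many solutions at once. The idea that we take from~\cite{GJW24} is to resample the input gradually. If the algorithm has small influence, then with a probability that is not too small its output never jumps, so it cannot cross the gap. This scheme gave the sharp threshold for independent sets~\cite{Wei22} and a bound within a constant factor for random $k$-SAT~\cite{BH21}. Huang and Sellke~\cite{HS25} added a positivity argument that handles small success probabilities, and we use it as well.

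For perfect matchings the gap is easy to see. The symmetric difference of two of them covers every vertex an even number of times, and a random hypergraph has no such edge set of size much below $nd^{-2/(k-2)}$. This is the scale familiar from even covers~\cite{GKM22}. So all solutions are isolated. Isolation was proposed as a source of hardness in~\cite{ZM08}, and was recently studied for the perceptron in~\cite{GHLS26}.

For near-perfect matchings, pairs of solutions give only the exponent $2/(k-2)$. To reach $1/(k-2)$ we prove that a ball of a suitable radius contains only boundedly many well-separated solutions. The proof uses a star--edge entropy inequality of the kind found in~\cite{Bow10,BS18}, together with the pinning lemma of~\cite{Mon08,RT12}. The main new estimate is Lemma~\ref{lem:negative}, which shows that the inequality fails for every nearly integral fractional matching. A second new ingredient is the covering argument of Theorem~\ref{thm:general}. It lets us use a symmetric many-solution OGP for one hypergraph, where~\cite{Wei22,BH21} use asymmetric ones for a sequence of instances.

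\subsubsection*{Notation}
We identify a hypergraph with its edge set. The distance between matchings $M$ and $M'$ is $|M\sd M'|$. We write $\cM_u(H)$ for the set of matchings of $H$ that leave at most $u$ vertices uncovered. Logarithms are natural. The symbols $\Ent$, $\MI$ and $h$ denote entropy, mutual information and the binary entropy function. The letters $C$ and $c$ denote positive constants that depend only on $k$ and may change between uses. ``With high probability'' (w.h.p.) and $o(\cdot)$ refer to $n\to\infty$. The notation $o_d(1)$ refers to $d\to\infty$, uniformly in $n$.

\section{Main Results}

\subsection{Finding a Perfect Matching}

An \emph{algorithm} $A$ maps a hypergraph $H$ and an independent seed $\omega$ to a set of $k$-sets. We usually suppress $\omega$. Throughout the paper,
\[
H\sim\HH(n,p)\qquad\text{and}\qquad G\sim\HH(n,2p).
\]
A uniformly random subset of the edges of $G$ has the law of $H$. So, given $G$, any function of $H$ becomes a function on the unbiased cube $\{0,1\}^G$.

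\subsubsection{Polynomials, Circuits, and Local Algorithms}

Let $F$ map hypergraphs to a Euclidean space. Its total influence on the cube $\{0,1\}^G$ is
\[
\Inf_G(F)=\sum_{S\subseteq G}|S|\,\|\widehat F_S\|^2=\frac14\sum_{e\in G}\E\,\|F(X)-F(X\sd\{e\})\|^2,
\]
where $X$ is a uniform subset of $G$ and the $\widehat F_S$ are the Fourier coefficients.

\begin{definition}
Let $D\ge1$. An algorithm $A$ is \emph{$(D,u)$-stable} if there is a function $F=F(\cdot,\omega)$ such that $\E_{G,\omega}\Inf_G(F)\le Dn$ and
\begin{equation}\label{eq:stable}
|A(H)\sd A(H')|\le 2u+\|F(H)-F(H')\|^2
\end{equation}
for every seed and all $H,H'$ with $A(H)\in\cM_u(H)$ and $A(H')\in\cM_u(H')$.
\end{definition}

We have three examples in mind. Each may depend on the seed.

\paragraph{Polynomials.} Let $f=(f_e)$ be indexed by $k$-sets, where each $f_e$ is a polynomial of degree at most $r$ in the edge indicators of $H$. Assume that $\E\|f(H)\|^2\le\Gamma n$ with $\Gamma\ge1$. A \emph{$u$-rounding} of $f$ is any algorithm with the following property. Whenever it outputs some $M\in\cM_u(H)$, we have $f_e\ge2/3$ for $e\in M$ and $f_e\le1/3$ for $e\notin M$, with at most $u$ exceptions in total. The exceptional coordinates may be repaired using unlimited computation.

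\paragraph{Circuits.} A circuit has one input and one output for each $k$-set. It has AND and OR gates of unbounded fan-in, with negations at the inputs. Its size $S\ge n$ counts all nodes.

\paragraph{Local algorithms.} An algorithm is \emph{$r$-local} if $A(H)\subseteq H$ and, for each seed, whether an edge $e$ is selected depends only on the edges of $H$ within distance $r$ of $e$. Here two edges are adjacent if they intersect.

\begin{proposition}\label{prop:classes}
Let $d,r\ge1$ and $u\ge0$. The following algorithms are $(D,u)$-stable:
\begin{enumerate}
\item[(a)] $u$-roundings of degree-$r$ polynomials, with $D=9\Gamma r$;
\item[(b)] circuits of depth $r$ and size $S$, with $D=(C\log S)^{r+2}$;
\item[(c)] $r$-local algorithms, with $D=(2kd)^{r+1}$.
\end{enumerate}
\end{proposition}

\subsubsection{The Threshold $p=n^{-k/2}$}

\begin{theorem}\label{thm:perfect-hard}
For every $k\ge3$ there is $c>0$ with the following property. Let $1\le d=o(n^{k/2-1})$, put $\ell=nd^{-2/(k-2)}$, and let $0\le u\le c\,\ell/\log n$. If $A$ is $(D,u)$-stable with $D=o(\ell)$, then $A(H)\in\cM_u(H)$ with probability $o(1)$.
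\end{theorem}

In particular, $A$ finds a perfect matching with probability $o(1)$. If $p=n^{-k/2-\gamma}$ with $0<\gamma<k/2-1$, then $\ell=n^{2\gamma/(k-2)}$. Constant success probability then requires polynomials (with bounded $\Gamma$) of degree $\Omega(\ell)$, and depth-$r$ circuits of size $\exp(\Omega(\ell^{1/(r+2)}))$. If $d=O(\log n)$, then $\ell=n^{1-o(1)}$.

The next result shows that efficient algorithms do exist on the other side of this exponent.

\begin{theorem}\label{thm:perfect-alg}
For every $k\ge3$ and $\gamma>0$ there is a deterministic polynomial-time algorithm that w.h.p.\ finds a perfect matching of $H$, provided that $k\mid n$ and $p\ge n^{-k/2+\gamma}$.
\end{theorem}

We do not claim that this algorithm is stable. So Theorems~\ref{thm:perfect-hard} and~\ref{thm:perfect-alg} meet at the same exponent but concern different classes. In the sparse problem, which we state next, both bounds concern the same class.

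\subsection{Near-Perfect Matchings in Sparse Hypergraphs}

In this subsection $d$ is a constant that does not depend on $n$.

\begin{theorem}\label{thm:sparse-hard}
Fix $k\ge3$ and $\eta\in(0,1)$, and let $d$ be sufficiently large. Put $u=nd^{-1/(k-2)-\eta}$. If $A$ is $(D,u)$-stable with $D=o(n)$, then $A(H)\in\cM_u(H)$ with probability $o(1)$.
\end{theorem}

\begin{theorem}\label{thm:sparse-alg}
Fix $k\ge3$ and let $d$ be sufficiently large. There are $r=r(k,d)$ and an $r$-local algorithm which, for all large $n$, with probability at least $0.99$ outputs a matching of $H$ that leaves at most $nd^{-1/(k-2)}(\log d)^7$ vertices uncovered.
\end{theorem}

By Proposition~\ref{prop:classes}(c), the algorithm of Theorem~\ref{thm:sparse-alg} is stable with $D=O(1)$. Hence $1/(k-2)$ is the exact exponent for local algorithms, and also for the whole class of stable algorithms with $D=o(n)$. To beat it one needs polynomials of degree $\Omega(n)$, or depth-$r$ circuits of size $\exp(\Omega(n^{1/(r+2)}))$.

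Theorem~\ref{thm:perfect-hard} is proved in Section~\ref{sec:perfect} and Theorem~\ref{thm:sparse-hard} in Section~\ref{sec:sparse}. The two algorithms are given, with full proofs, in Appendix~\ref{app:alg}.

\subsection{The Overlap Gap Properties}

Both lower bounds come from one geometric property of $G$.

\begin{definition}
A hypergraph $G$ has the \emph{$(u,s,R)$-OGP} if $\cM_u(G)$ contains no $R+1$ matchings whose pairwise distances all lie in $(s,6s]$.
\end{definition}

For $R=1$ this is the classical gap between pairs of solutions. For larger $R$ it allows every distance to occur, but it limits the number of directions in which a solution can move.

\begin{theorem}\label{thm:ogp}
For every $k\ge3$ there is $c_0\in(0,1/(40k)]$ with the following property. If $1\le d=o(n^{k/2-1})$, $s=c_0nd^{-2/(k-2)}$ and $u\le s/\log n$, then w.h.p.\ $G$ has the $(u,s,1)$-OGP.
\end{theorem}

\begin{theorem}\label{thm:mogp}
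Fix $k\ge3$ and $\eta\in(0,1)$, and let $d$ be a sufficiently large constant. Put
\[
\eps=d^{-1/(k-2)-\eta},\qquad \sigma=d^{-1/(k-2)-\eta/2}.
\]
There is $R=R(k,d,\eta)$ such that w.h.p.\ $G$ has the $(\eps n,\sigma n,R)$-OGP.
\end{theorem}

\section{Proofs for the Perfect Matching Problem}\label{sec:perfect}

\subsection{Stability of the Three Classes}

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
(a) Take $F=3f$. Suppose that $e\in A(H)\sd A(H')$ is exceptional for neither input. Then $|f_e(H)-f_e(H')|\ge1/3$, which gives~\eqref{eq:stable}. Setting the variables outside $G$ to zero does not raise the degree. Hence $\E\,\Inf_G(F)\le r\,\E\|F(H)\|^2\le9\Gamma rn$.

(b) Give the $k$-sets distinct nonzero binary names of length $O(\log n)$. For a vertex $v$ and a position $i$, let $F_{v,i}\in\{0,1\}$ be the OR of the outputs $e\ni v$ whose name has a $1$ in position $i$. If the output is a matching, then $(F_{v,i})_i$ is the name of the edge covering $v$, or zero if there is none. Two matchings $M,M'$ give different strings at no fewer than $k|M\sd M'|/2$ vertices, so~\eqref{eq:stable} holds.

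We use Boppana's form~\cite{Bop97} of the Linial--Mansour--Nisan theorem~\cite{LMN93}; see also~\cite[Theorem~4.30]{OD14}. It says that a function computed by a layered alternating circuit of depth $r'\ge2$ and size $S'$ has total influence at most $(C\log S')^{r'-1}$. Each $F_{v,i}$, restricted to $\{0,1\}^G$, has such a circuit with $r'=r+2$ and $S'=O(S^2)$. Now sum over the $O(n\log n)$ coordinates.

(c) Let $F$ be the indicator vector of $A(H)$. Flipping an edge affects only edges within distance $r$ of it in $G$. So $\Inf_G(F)$ is at most the number of ordered pairs of edges of $G$ at distance at most $r$. Counting chains of intersecting edges, this has expectation at most $2dn\sum_{j\le r}(2kd)^j\le n(2kd)^{r+1}$.
\end{proof}

\subsection{The OGP Defeats Stable Algorithms}

\begin{theorem}\label{thm:general}
Let $\delta\in(0,1]$, $s>0$ and $4u\le s\le n/(40k)$. Suppose that $G$ has the $(u,s,R)$-OGP with probability at least $1-\delta/4$. If $A$ is $(D,u)$-stable and $A(H)\in\cM_u(H)$ with probability at least $\delta$, then
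\[
D\ge\frac{\delta^3s}{5000\,k\log(8R/\delta^2)}.
\]
\end{theorem}

\begin{proof}
With probability at least $\delta/2$ over $(G,\omega)$, the algorithm succeeds on at least a $\delta/2$ fraction of the subsets of $G$. By Markov's inequality, $\Inf_G(F)>8Dn/\delta$ with probability at most $\delta/8$. So we can fix $(G,\omega)$ such that $G$ has the OGP, the success fraction is at least $\delta/2$, and $\Inf_G(F)\le8Dn/\delta$.

Let $L$ be the least even integer that is at least $256Dn/(s\delta^3)$. Then $L\le258Dn/(s\delta^3)$. Let $X_0$ be a uniform subset of $G$. Obtain $X_{i+1}$ from $X_i$ by resampling each coordinate independently with probability $1/L$. Call a pair $(X,X')$ \emph{good} if $A$ succeeds on both inputs and $|A(X)\sd A(X')|\le s$. We bound in two ways the probability $\pi$ that the $L$ consecutive pairs in $X_0,\dots,X_L$ are all good.

\emph{Lower bound.} The noise operator is positive semidefinite and fixes constants, so $A$ succeeds on both $X_0$ and $X_1$ with probability at least $\delta^2/4$. Also
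\[
\E\|F(X_0)-F(X_1)\|^2=2\sum_S\big(1-(1-1/L)^{|S|}\big)\|\widehat F_S\|^2\le\frac2L\,\Inf_G(F).
\]
Thus $\|F(X_0)-F(X_1)\|^2>s/2$ with probability at most $\delta^2/8$. By~\eqref{eq:stable} and $2u\le s/2$, the pair $(X_0,X_1)$ is good with probability at least $\delta^2/8$.

We now use the positivity argument of~\cite{HS25}. The operator
\[
Tg(x)=\E\big[\mathbf 1\{(x,X_1)\text{ is good}\}\,g(X_1)\mid X_0=x\big]
\]
is self-adjoint, because the chain is reversible and goodness is symmetric. Since $L$ is even, Jensen's inequality for the spectral measure of $T$ gives
\[
\pi=\langle1,T^L1\rangle\ge\langle1,T1\rangle^L\ge(\delta^2/8)^L.
\]

\emph{Upper bound.} Fix a maximal subset of $\cM_u(G)$ with pairwise distances greater than $s$, and call its members \emph{centers}. Assign to each $M\in\cM_u(G)$ a center $z(M)$ within distance $s$. The centers within distance $3s$ of a given center have pairwise distances in $(s,6s]$. By the OGP, there are at most $R$ of them.

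If all pairs are good, then the centers $z(A(X_i))$ move by at most $3s$ in each step. So $z(A(X_L))$ belongs to a list of at most $R^L$ centers that is determined by $X_0$. A center $z$ has at least $n/(2k)\ge20s$ edges, and $A(X_L)\subseteq X_L$. Therefore $X_L$ contains at least $95\%$ of the edges of some center on the list.

Given $X_0$, the edges of $G$ lie in $X_L$ independently, each with probability at most $(1+1/\ee)/2<0.7$. By Hoeffding's inequality, a given center has $95\%$ of its edges in $X_L$ with probability at most $\ee^{-|z|/8}\le\ee^{-n/(16k)}$. Hence $\pi\le R^L\ee^{-n/(16k)}$.

The two bounds give $L\log(8R/\delta^2)\ge n/(16k)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perfect-hard}]
Take $c=c_0$. If the success probability stayed above some $\delta>0$ along a subsequence, then Theorems~\ref{thm:ogp} and~\ref{thm:general} would give $D=\Omega(\ell)$ along it.
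\end{proof}

\subsection{Proof of the Pairwise Gap}

\begin{lemma}\label{lem:first}
Let $j\ge1$ be an integer and let $j\le v\le kj\le n$. The probability that some $j$ edges of $G$ cover at most $v$ vertices is at most $(\ee n/j)^v\big(Cd(j/n)^{k-1}\big)^j$.
\end{lemma}

\begin{proof}
There are at most $(\ee n/j)^v$ sets of $\lfloor v\rfloor$ vertices. Inside each, there are at most $(\ee(kj)^k/j)^j$ ways to choose $j$ distinct $k$-sets. Each choice is present with probability $(2d/n^{k-1})^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ogp}]
Let $M,M'\in\cM_u(G)$ be at distance $j\in(s,6s]$. Every vertex lies in at most two edges of $M\sd M'$. A vertex that lies in exactly one is uncovered by $M$ or by $M'$. So $M\sd M'$ covers at most $kj/2+u$ vertices. By Lemma~\ref{lem:first}, such a set of $j$ edges exists with probability at most
\[
(\ee n/j)^u\big(Cd(j/n)^{k/2-1}\big)^j .
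\]
The first factor is at most $\ee^{2j}$. The second is at most $(C(6c_0)^{k/2-1})^j\le\ee^{-3j}$ if $c_0$ is small. Since $s\to\infty$, the sum over $j>s$ tends to zero.
\end{proof}

\section{Proofs for the Near-Perfect Matching Problem}\label{sec:sparse}

In this section $d$ is a large constant, and $\eps,\sigma$ are as in Theorem~\ref{thm:mogp}. Let $N=|G|$. W.h.p.\ $1\le N\le dn$, and we assume this throughout.

Let $\mu$ be a probability measure on the matchings of $G$, and let $M\sim\mu$. Put $q_e=\mu(e\in M)$. Let $Y_v$ be the edge of $M$ that covers $v$, or a blank symbol if $v$ is uncovered. The \emph{Bethe entropy} of $\mu$ is
\[
\cB(\mu)=\sum_v\Ent(Y_v)-(k-1)\sum_{e\in G}h(q_e).
\]
We first show that $\cB(\mu)$ cannot be very negative if $\mu$ has weak correlations. We then show that it is negative if $\mu$ is spread over a small ball of near-perfect matchings.

\subsection{An Entropy Inequality}

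Call $\mu$ \emph{$\zeta$-decorrelated} if $N^{-2}\sum_{e,f\in G}\MI(\mathbf1_{e\in M};\mathbf1_{f\in M})\le\zeta$.

\begin{lemma}\label{lem:bethe}
For all $k$, $d\ge1$ and $\xi>0$ there is $\zeta>0$ such that, w.h.p., every $\zeta$-decorrelated measure $\mu$ on the matchings of $G$ has $\cB(\mu)\ge-\xi n$.
\end{lemma}

\begin{proof}
Fix a large integer $m$, and consider a tuple $(M_1,\dots,M_m)$ of matchings. The \emph{type} of an edge $e$ is $\alpha(e)=\{i:e\in M_i\}$. The type $\tau(v)$ of a vertex is the set of nonempty types of the edges at $v$. These are pairwise disjoint subsets of $[m]$. Let $\nu$ be the empirical distribution of the vertex types, and let $N_\alpha$ be the number of edges of type $\alpha$.

We count the tuples with given $\nu$ and $(N_\alpha)_{\alpha\ne\emptyset}$. There are at most $\ee^{n\Ent(\nu)}$ ways to assign the vertex types. For each $\alpha\neq\emptyset$, the $kN_\alpha$ vertices with $\alpha\in\tau(v)$ must then be split into $N_\alpha$ edges. This can be done in at most $(\ee k^kN_\alpha^{k-1})^{N_\alpha}$ ways. The tuple has $\sum_{\alpha\neq\emptyset} N_\alpha$ distinct edges. So the expected number of such tuples in $G$ is at most $\ee^{n\Phi}$, where
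\[
\Phi=\Ent(\nu)+\sum_{\alpha\ne\emptyset}\frac{N_\alpha}n\log\Big(Cd\,(N_\alpha/n)^{k-1}\Big).
\]
There are polynomially many choices of the parameters. Hence w.h.p.\ every $m$-tuple of matchings in $G$ has $\Phi\ge-1$. Fix such a $G$.

Let $P(\alpha)=N_\alpha/N$ be the empirical distribution of the types of all edges of $G$, including the empty type. Since $N\le dn$, we get
\begin{equation}\label{eq:Phi}
-1\le\Phi\le\Ent(\nu)-(k-1)\frac Nn\,\Ent(P)+O_{k,d}(1).
\end{equation}
Now draw $M_1,\dots,M_m$ independently from $\mu$ and take expectations.

\emph{Vertices.} By concavity, $\E\,\Ent(\nu)$ is at most the entropy of $\tau(v)$ for a uniformly random vertex $v$. If $v$ has degree $\Delta$, then $\tau(v)$ is determined by a word in $\{0,\dots,\Delta\}^m$ that records which edge at $v$, if any, each $M_i$ uses. Encode $\Delta$ with $(\Delta+1)\log2$ nats and the letter counts with $\Delta\log(m+1)$ nats. Given the counts, the word costs at most $m$ times its empirical entropy. By concavity, that empirical entropy has expectation at most $\Ent(Y_v)$. The average degree is at most $kd$, so
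\[
\E\,\Ent(\nu)\le\frac mn\sum_v\Ent(Y_v)+O_{k,d}(\log m).
\]

\emph{Edges.} The measure $\E P$ is the average over $e$ of the product measures $\mathrm{Ber}(q_e)^{\otimes m}$. By concavity, $\Ent(\E P)\ge\frac mN\sum_eh(q_e)$. By Pinsker's inequality, the law of $(\alpha(e),\alpha(f))$ is within total variation distance $\sqrt{m\,\MI(\mathbf1_{e\in M};\mathbf1_{f\in M})}$ of the product of its marginals. Averaging over $e$ and $f$ gives $\operatorname{Var}P(\alpha)\le\sqrt{m\zeta}$ for every $\alpha$. Entropy is uniformly continuous on distributions with $2^m$ atoms. So if $\zeta$ is small in terms of $m$, then $\E\,\Ent(P)\ge\Ent(\E P)-1$.

Inserting these bounds in~\eqref{eq:Phi} gives $m\,\cB(\mu)/n\ge-O_{k,d}(\log m)$. Choose $m$ large, and then $\zeta$ small.
\end{proof}

\subsection{Nearly Integral Fractional Matchings}

Put
\[
a=\frac\eta{20k},\qquad\rho=d^{-1/(k-2)-\eta/4}.
\]
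For vertex sets $X_2,\dots,X_k$, let $E(X_2,\dots,X_k)$ be the number of edges of $G$ that contain distinct vertices $v_2\in X_2,\dots,v_k\in X_k$. The remaining vertex of the edge is unrestricted.

\begin{lemma}\label{lem:sparse}
For large $d$, w.h.p.\ $G$ has the following two properties.
\begin{enumerate}
\item[(P1)] Any $j\le\rho n$ edges cover at least $(1+a)j$ vertices.
\item[(P2)] For all $X_2,\dots,X_k$,
\[
E(X_2,\dots,X_k)\le12\,dn\prod_{i=2}^k\frac{|X_i|}n+10k\big(\sigma n+\max_i|X_i|\big)\log d .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:first}, (P1) fails for a given $j$ with probability at most $(Cd(j/n)^{k-2-a})^j$. Since $d\rho^{k-2-a}\le d^{-\eta/8}$, this is at most $2^{-j}$. It also tends to zero for each fixed $j$. So the sum over $j$ tends to zero.

For (P2), write $y=\sigma n+\max_i|X_i|$. For fixed sets, $E(X_2,\dots,X_k)$ is binomial with mean at most $2dn\prod_i(|X_i|/n)$. A binomial variable exceeds $x$ with probability at most $2^{-x}$ whenever $x$ is at least six times its mean. So the bound fails with probability at most $d^{-6ky}$. The number of vertex sets of size at most $y$ is at most $(1+\sigma)^n\sigma^{-y}\le(\ee/\sigma)^y\le d^{2y}$. A union bound over the sets and over the values of $y$ completes the proof.
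\end{proof}

A \emph{fractional matching} is a vector $q\in[0,1]^G$ with $\sum_{e\ni v}q_e\le1$ for every $v$. We write
\[
W=\sum_eh(q_e),\qquad h^*_v=\max_{e\ni v}h(q_e),\qquad x_v=1-\max_{e\ni v}q_e,
\]
where an empty maximum is $0$.

\begin{lemma}\label{lem:negative}
Let $d$ be large and let $G$ satisfy (P1) and (P2). Let $q$ be a fractional matching with
\begin{equation}\label{eq:near}
\sum_e\min(q_e,1-q_e)\le6\sigma n\qquad\text{and}\qquad\sum_vx_v\le7k\sigma n.
\end{equation}
Then $\sum_vh_v^*\ge(1+a/2)W-o_d(1)\,\sigma n$, where the error term is uniform in $G$ and $q$.
\end{lemma}

\begin{proof}
\emph{Step 1: sorting the edges.} Let $J=\lceil4/a\rceil$ and $t_j=d^{-a(1+j/J)}$ for $0\le j\le J$. For some $j<J$, the edges with $t_{j+1}\le q_e<t_j$ contribute at most $W/J$ to $W$. Put $t=t_j$ and $t'=t_{j+1}$. Then $d^{-2a}\le t\le d^{-a}$ and $t'/t=d^{-a/J}$.

Call an edge \emph{light} if $q_e<t'$, \emph{heavy} if $t\le q_e\le1-t$, and \emph{firm} if $q_e>1-t$. Let $W_{\rm l},W_{\rm h},W_{\rm f}$ be the contributions of these classes to $W$, so that
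\begin{equation}\label{eq:window}
W_{\rm l}+W_{\rm h}+W_{\rm f}\ge(1-1/J)W.
\end{equation}
Firm edges are pairwise disjoint. Call a vertex \emph{cold} if it lies in a firm edge, or equivalently if $x_v<t$. At a cold vertex $v$, the edges other than the firm one have total weight at most $x_v$. In particular, no heavy edge contains a cold vertex. Moreover,
\begin{equation}\label{eq:cold}
\sum_{v\text{ cold}}h_v^*\ge\sum_{v\text{ cold}}h(x_v)=kW_{\rm f}.
\end{equation}

\emph{Step 2: heavy edges.} By~\eqref{eq:near} there are at most $6\sigma n/t\le\rho n$ heavy edges. For each $z>0$, apply (P1) to the heavy edges with $h(q_e)>z$. The vertices they cover are not cold and have $h_v^*>z$. Integrating over $z$ gives
\begin{equation}\label{eq:heavy}
\sum_{v\text{ not cold}}h_v^*\ge(1+a)W_{\rm h}.
\end{equation}

\emph{Step 3: light edges.} If $v$ is cold, let $y_v$ be the least power of two that is at least $\max(x_v,\sigma)$. Then $y_v<2t<1$. If $v$ is not cold, let $y_v=1$. Put
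\[
\kappa=\frac{k-1}k-a,\qquad w_e=\prod_{v\in e}y_v^\kappa,\qquad Z=\sum_{e\text{ light}}q_e\log\frac{\ee\,w_e}{q_e}.
\]
Since $h(q)\le q\log(\ee/q)$, we have
\[
W_{\rm l}\le Z+\kappa\sum_{v\text{ cold}}\log\frac1{y_v}\sum_{e\ni v,\ e\text{ light}}q_e
\le Z+\kappa\sum_{v\text{ cold}}h(x_v)=Z+\kappa kW_{\rm f}.
\]
Adding $W_{\rm f}$ to both sides gives
\begin{equation}\label{eq:light}
W_{\rm l}+W_{\rm f}\le(1-a)kW_{\rm f}+Z.
\end{equation}

\emph{Step 4: $Z\le o_d(1)\sigma n$.} The function $q\mapsto q\log(\ee w/q)$ has maximum $w$, and $w_e\le1$. So the term of $Z$ indexed by $e$ is at most $\min\{w_e,\,t'\log(\ee/t')\}$.

Let $X(y)=\{v:y_v=y\}$. We claim that
\[
|X(y)|\le\frac{14k\sigma n}{\min(y,t)} .
\]
If $y=1$, then its members have $x_v\ge t$. If $2\sigma\le y<1$, then they have $x_v>y/2$. In both cases the claim follows from~\eqref{eq:near}. If $y<2\sigma$, it follows from $|X(y)|\le n$.

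Group the light edges by the ordered list $y_1\le\dots\le y_k$ of the values at their vertices. There are at most $(C\log d)^k$ groups. Within a group, $w_e$ has the common value $w=\prod_iy_i^\kappa$. By (P2), the group has at most $E_1+E_2$ edges, where
\[
E_1=Cdn\prod_{i=2}^k\frac\sigma{t\,y_i},\qquad E_2=\frac{C\sigma n\log d}{\min(y_2,t)} .
\]
Since $y_1$ is at most the geometric mean of $y_2,\dots,y_k$, and every $y_i\ge\sigma$,
\[
w\le\prod_{i=2}^ky_i^{\kappa k/(k-1)}\le\sigma^{-ak}\prod_{i=2}^ky_i .
\]
Now $d\sigma^{k-2}\le d^{-\eta/2}$, $t^{-(k-1)}\le d^{\eta/10}$ and $\sigma^{-ak}\le d^{3\eta/40}$. Therefore
\[
E_1w\le C\sigma n\cdot d\sigma^{k-2}\,t^{-(k-1)}\sigma^{-ak}\le C\sigma n\,d^{-\eta/4}.
\]
For $E_2$ there are two cases. If $y_2=1$, then
\[
E_2\,t'\log(\ee/t')\le C\sigma n\,d^{-a/J}\log^2d.
\]
If $y_2<1$, then $y_2<2t$ and $w\le y_2^{2\kappa}$. Since $k\ge3$, we have $2\kappa-1\ge0.3$, and so
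\[
E_2w\le C\sigma n\,y_2^{2\kappa-1}\log d\le C\sigma n\,d^{-0.3a}\log d .
\]
Every group thus contributes at most $\sigma n$ times a fixed negative power of $d$. This proves the bound on $Z$.

\emph{Conclusion.} By~\eqref{eq:light} and Step 4, $kW_{\rm f}\ge(1+a)(W_{\rm l}+W_{\rm f})-o_d(1)\sigma n$. Combining this with~\eqref{eq:window}, \eqref{eq:cold} and~\eqref{eq:heavy},
\[
\sum_vh_v^*\ge(1+a)(1-1/J)W-o_d(1)\sigma n\ge(1+a/2)W-o_d(1)\sigma n.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:mogp} and~\ref{thm:sparse-hard}}

\begin{proof}[Proof of Theorem~\ref{thm:mogp}]
Let $\zeta$ be given by Lemma~\ref{lem:bethe} with $\xi=a\sigma/32$. Put $r=\lceil2/\zeta\rceil$ and $R=2^{r+1}$. Assume that $G$ satisfies the conclusions of Lemmas~\ref{lem:bethe} and~\ref{lem:sparse}. Suppose that $R+1$ matchings in $\cM_{\eps n}(G)$ have pairwise distances in $(\sigma n,6\sigma n]$, and let $M$ be uniform among them.

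We first remove correlations by pinning~\cite{Mon08,RT12}. Let $e_1,e_2,\dots$ be independent uniform edges of $G$, and put $B_i=\mathbf1_{e_i\in M}$. Let $h_j$ be the entropy of $B_{j+1}$ given $B_1,\dots,B_j$ and all the $e_i$. By symmetry,
\[
h_j-h_{j+1}=\MI\big(B_{j+1};B_{j+2}\mid B_1,\dots,B_j,(e_i)_i\big).
\]
Since $0\le h_j\le\log2$, this is at most $1/r$ for some $j<r$. By Markov's inequality, the law $\mu$ of $M$ given $(e_i,B_i)_{i\le j}$ is $\zeta$-decorrelated with probability at least $1/2$. It is a point mass with probability at most $2^j/(R+1)<1/2$. So we can fix a $\zeta$-decorrelated $\mu$ that is uniform on at least two of our matchings. By Lemma~\ref{lem:bethe}, $\cB(\mu)\ge-a\sigma n/32$.

Let $q$ be the vector of marginals of $\mu$. Two independent samples from $\mu$ differ with probability at least $1/2$. Hence
\[
W\ge\sum_eq_e(1-q_e)=\tfrac12\,\E|M\sd M'|\ge\sigma n/4 .
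\]
Fix $M_*$ in the support of $\mu$. Then $\sum_e|q_e-\mathbf1_{e\in M_*}|=\E|M\sd M_*|\le6\sigma n$. This gives the first bound in~\eqref{eq:near}. It also gives $\sum_vx_v\le\eps n+k\sum_{e\in M_*}(1-q_e)\le7k\sigma n$, which is the second.

Let $b_v$ be the probability that $v$ is uncovered. Then $\sum_vh(b_v)\le nh(\eps)=o_d(1)\sigma n$ by concavity. The variable $Y_v$ is determined by whether $v$ is covered, together with the indicators of all but any one of the edges at $v$. So
\[
\Ent(Y_v)\le\sum_{e\ni v}h(q_e)-h_v^*+h(b_v).
\]
Summing over $v$ and applying Lemma~\ref{lem:negative},
\[
\cB(\mu)\le W-\sum_vh_v^*+\sum_vh(b_v)\le-\frac a2W+o_d(1)\sigma n\le-\frac{a\sigma n}{16}
\]
for large $d$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse-hard}]
For large $d$ we have $4\eps\le\sigma\le1/(40k)$. If the success probability stayed above some $\delta>0$ along a subsequence, then Theorems~\ref{thm:mogp} and~\ref{thm:general}, with $s=\sigma n$, would give $D=\Omega(n)$ along it.
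\end{proof}

\appendix

\section{The Algorithms}\label{app:alg}

\subsection{Perfect Matchings above $n^{-k/2}$}

We prove Theorem~\ref{thm:perfect-alg}. We may assume that $\gamma<1/2$. The gadget below is a sparse absorber of the kind used in~\cite{FK22}. We arrange the gadgets along a template, as in~\cite{Mon19}.

\paragraph{The gadget.} Let $Q$ be a simple $k$-regular bipartite graph of girth greater than $(k+3)/(2\gamma)+1$. One can take the bipartite double cover of a $k$-regular graph of large girth~\cite{ES63}. Fix a vertex $o$ of $Q$.

The vertices of the gadget are the edges of $Q$. For each vertex $z\ne o$ of $Q$, the $k$ edges of $Q$ at $z$ form a hyperedge. The $k$ edges of $Q$ at $o$ are the \emph{roots}, and the other $v_0$ vertices of the gadget form its \emph{interior}. Each hyperedge contains at most one root. The side of $Q$ that does not contain $o$ gives a perfect matching of the whole gadget, which we call its \emph{on} state. The other side gives a perfect matching of the interior, its \emph{off} state.

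For a nonempty set $J$ of hyperedges, let $i(J)$ be the number of interior vertices that it covers. We claim that
\begin{equation}\label{eq:balance}
i(J)-(k/2-\gamma)|J|\ge
\begin{cases}1/2&\text{always},\\ 3/2&\text{if $J$ covers no root}.\end{cases}
\end{equation}
View $J$ as a set of vertices of $Q$. Suppose it sends $g$ edges to $o$ and $g'$ edges to the other vertices outside $J$. Then the left side of~\eqref{eq:balance} equals $(g'-g)/2+\gamma|J|$. If $|J|\ge(k+3)/(2\gamma)$, this is at least $3/2$, because $g\le k$. Otherwise $J\cup\{o\}$ induces a forest. Each component of $Q[J]$ is then a tree with at least $k$ outgoing edges, at most one of which goes to $o$. So $g'-g\ge k-2\ge1$, and $g'\ge3$ if $g=0$. This proves~\eqref{eq:balance}.

\paragraph{The template.} Let $K=\lfloor n/\log^3n\rfloor$ and $U=\{1,\dots,2K\}$. Let $\cT$ be the family of $k$-subsets of $U$ that lie in an interval of $2k$ consecutive integers. Then $|\cT|=O(K)$, and each vertex lies in $O(1)$ members of $\cT$. Outside $U$, fix $\lceil\log_2n\rceil+1$ disjoint \emph{pools}, each of $\lfloor n/(4\log_2n)\rfloor$ vertices.

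\begin{lemma}\label{lem:gadgets}
W.h.p.\ the following holds for every pool $P$, every $r\ge1$, every family of $r$ members of $\cT$, and every $F\subseteq P$ with $|F|\le v_0r$. There is a copy of the gadget in $H$ whose root set belongs to the family and whose interior lies in $P\setminus F$.
\end{lemma}

\begin{proof}
By monotonicity we may take $p=n^{-k/2+\gamma}$. Fix $P$, $F$ and the family, and note that $P'=P\setminus F$ has at least $|P|/2$ vertices. Keep $r'=\Omega(r)$ pairwise disjoint members of the family, and order each of them. Consider all embeddings of the gadget into the complete hypergraph with one of these root sets and with interior in $P'$.

Let $\lambda$ be the expected number of these embeddings that are present in $H$. Let $\bar\Delta$ be the expected number of ordered pairs of present embeddings that share a hyperedge, including equal pairs. Janson's inequality~\cite[Theorem~2.14]{JLR00} says that none is present with probability at most $\exp(-\lambda^2/(2\bar\Delta))$.

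Fix the first embedding of a pair, and let $J$ be the set of its hyperedges that are shared. Then $i(J)$ interior vertices of the second embedding have $O(1)$ possible positions. If $J$ covers a root, then the root set of the second embedding is also determined. Hence, by~\eqref{eq:balance},
\[
\frac{\bar\Delta}{\lambda^2}\le O(1)\sum_J\frac{(r')^{-\mathbf1\{J\text{ covers a root}\}}}{|P'|^{i(J)}p^{|J|}}
\le(\log n)^{O(1)}\Big(n^{-3/2}+\frac{n^{-1/2}}r\Big).
\]
Since $r\le n$, the failure probability is at most $\exp(-rn^{1/3})$. There are $n^{O(r)}$ choices of $P$, $F$ and the family, so a union bound applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perfect-alg}]
The algorithm has four steps.

\emph{Step 1.} Go through the pools in turn. In each pool, use exhaustive search to add gadgets with disjoint interiors, rooted at members of $\cT$ that do not yet have one, until no more can be added. By Lemma~\ref{lem:gadgets}, each pool serves more than half of the remaining members. So in the end every member of $\cT$ has its own gadget.

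\emph{Step 2.} Take a maximal matching on the vertices that lie neither in $U$ nor in an interior. The set $Y$ of those left uncovered spans no edge. Put $y=\lceil n^{1-1/(4k)}\rceil$. Then $py^{k-1}\ge n^{1/4}$, so $n^y\exp(-p\binom yk)\to0$. Thus w.h.p.\ every set of $y$ vertices spans an edge, and $|Y|<y=o(K)$.

\emph{Step 3.} Cover the vertices $v\in Y$ one at a time, each by an edge made of $v$ and $k-1$ unused even elements of $U$. Steps 1 and 2 inspect only $k$-sets with at most one vertex in $U$. So the $k$-sets inspected for $v$ have not been inspected before. The search for $v$ fails with probability at most $\exp(-p\binom{\lfloor K/2\rfloor}{k-1})\le\exp(-n^{1/3})$.

\emph{Step 4.} The set $U'$ of unused vertices of $U$ contains all the odd ones. Its size is divisible by $k$, because its complement in $[n]$ is a disjoint union of edges and interiors. Cut $U'$, in increasing order, into consecutive blocks of size $k$. Each block belongs to $\cT$. Put the gadgets of these blocks in the on state and all other gadgets in the off state. Together with the edges from Steps 2 and 3, this is a perfect matching.

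The running time is $n^{O(v_0)}$, where $v_0$ depends only on $k$ and $\gamma$.
\end{proof}

\subsection{A Local Algorithm for Near-Perfect Matchings}

We prove Theorem~\ref{thm:sparse-alg}. Put
\[
w_*=d^{-1/(k-2)}(\log d)^7,\qquad b=\lceil\log_2d\rceil,\qquad T=\lceil12b\log d\rceil.
\]
Define $p'\ge p/T$ by $(1-p')^T=1-p$.

Let $M$ be a matching and $H'$ a hypergraph. An \emph{augmenting path} is a sequence $e_0,f_1,e_1,\dots,f_j,e_j$ with $0\le j\le b$ and the following properties. The $f_i$ are distinct edges of $M$, and the $e_i$ are pairwise disjoint edges of $H'$. Consecutive terms intersect. Every vertex of every $e_i$ is either uncovered by $M$ or lies in one of $f_1,\dots,f_j$. Replacing the $f_i$ by the $e_i$ gives a matching that covers $k$ more vertices. A path has at most $3kb$ vertices.

\begin{lemma}\label{lem:paths}
Let $M$ be a fixed matching with $wn\ge w_*n$ uncovered vertices, and let $H'\sim\HH(n,p')$. With probability $1-\ee^{-\Omega(n)}$, every set $F$ of at most $wn/2$ vertices is avoided by some augmenting path.
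\end{lemma}

\begin{proof}
Since $w\ge1/d$, there are at most $\exp(wn\log d)$ sets $F$. It suffices to show that each one fails with probability at most $(b+1)\exp(-c\,wn\log^2d)$. Let $X$ be the set of uncovered vertices outside $F$, so that $|X|\ge wn/2$.

Suppose first that $w\ge d^{-1/(2k)}$. Then $X$ spans no edge of $H'$ with probability at most $\exp(-c\,wn\sqrt d/T)$. An edge inside $X$ is a path with $j=0$, so this case is done.

Now suppose that $w<d^{-1/(2k)}$. At least $n/(2k)$ edges of $M$ avoid $F$. Choose disjoint sets $M_1,\dots,M_b$ of these edges, each of size at least $n/(4kb)$. Mark two distinct vertices of each such edge as its \emph{entry} and its \emph{exit}. Choose disjoint sets $X_0,\dots,X_b\subseteq X$ of size $x=\lceil wn/(4b)\rceil$.

Let $S_1$ consist of the $f\in M_1$ whose entry forms an edge of $H'$ with some $k-1$ vertices of $X_0$. For $1\le i<b$, let $S_{i+1}$ consist of the $f\in M_{i+1}$ whose entry forms an edge of $H'$ with the exit of some member of $S_i$ and some $k-2$ vertices of $X_i$. Different steps inspect different $k$-sets. Put
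\[
\Lambda=p'\binom x{k-2}\frac n{8kb}\ge\frac{c\,dw^{k-2}}{Tb^{k-1}}\ge c\log^3d,\qquad y_0=\frac{wn}{8kb}.
\]
Given $S_i$, the size of $S_{i+1}$ is binomial with mean at least $\min\{\Lambda|S_i|,\,n/(8kb)\}$. The same bound holds for $S_1$, with $y_0$ in place of $|S_i|$, because $\binom x{k-1}\ge y_0\binom x{k-2}$. By Chernoff's bound and induction,
\[
|S_i|\ge\min\{2^iy_0,\ n/(16kb)\}\qquad\text{for all }i\le b,
\]
except with probability $\exp(-\min\{\Lambda y_0,n/(8kb)\}/8)\le\exp(-c\,wn\log^2d)$ for each $i$.

Since $2^bw\ge1$, we get $|S_b|\ge n/(16kb)$. Then the exit of some member of $S_b$ forms an edge of $H'$ with $k-1$ vertices of $X_b$, except with probability $\exp(-\Lambda y_0/2)$. Tracing back through $S_b,\dots,S_1$ gives an augmenting path that avoids $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse-alg}]
Using the seed, give each $k$-set a random subset of $[T]$. Each index is included independently with probability $p'$, conditionally on the subset being nonempty. Let $H_i$ consist of the edges of $H$ whose subset contains $i$. Then $H_1,\dots,H_T$ are independent copies of $\HH(n,p')$.

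Start with the empty matching and perform $T$ rounds. In round $i$, consider the augmenting paths for the current matching and $H_i$. Using the seed, give them independent uniform colors from $[m]$, where $m=m(k,d)$ is large. Call a path \emph{spoiled} if it meets another path of the same color. Go through the colors in order, and select every unspoiled path that is disjoint from all paths selected earlier. The selected paths are disjoint, so we can augment along all of them. The whole procedure is $r$-local with $r=O(Tmb)$.

Two intersecting paths form a connected set of at most $4b+2$ edges of $H$, and the expected number of such sets is $O_{k,d}(n)$. So the expected number of spoiled paths, over all rounds, is $O_{k,d}(n)/m$. If $m$ is large, then with probability at least $0.995$ the spoiled paths cover at most $w_*n/4$ vertices in every round.

The matching at the start of round $i$ is independent of $H_i$. So w.h.p.\ the conclusion of Lemma~\ref{lem:paths} holds in every round that starts with an uncovered fraction $w\ge w_*$. In such a round, every augmenting path meets a selected path or a spoiled one. These paths therefore cover more than $wn/2$ vertices, and the selected ones cover more than $wn/4$. Hence at least $wn/(12kb)$ paths are selected, and $w$ is multiplied by at most $1-1/(12b)$.

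The uncovered fraction never increases, and $(1-1/(12b))^T\le1/d<w_*$. So after $T$ rounds it is at most $w_*$.
\end{proof}

\end{document}
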